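\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\scal}[1]{\langle #1\rangle}
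\newcommand{\dd}{\,{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Soliton resolution for the nonlinear Schr\"odinger equation in $d\geq 3$ with small conservative multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove almost sure soliton resolution for a class of focusing nonlinear Schr\"odinger equations in dimension $d\geq3$, perturbed by arbitrarily small and rare random phase kicks that conserve mass, momentum and energy. No symmetry or smallness is imposed on the data. Every solution that stays bounded in $H^1$ splits into decoupled solitons and a remainder that tends to zero in $L^q$, $2<q<\frac{2d}{d-2}$. For $d\geq5$, mass-supercritical nonlinearities and kicks separated by a minimal time, the remainder is a free wave up to an error that vanishes in $H^1$. The proof combines the dispersive estimate with a Borel--Cantelli argument and a rigidity theorem for solutions whose modulus does not depend on time.
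\end{abstract}

\section{Introduction}

\subsection{Statement of the result}

Let $d\geq3$ and $F(z)=g(|z|^2)z$, with $g$ real and continuous on $[0,\infty)$. We assume that $F$ is $C^1$ as a map of $\RR^2$, and that
\begin{equation}\label{eq:F}
|F'(z)|\lesssim m(z):=|z|^{p_1-1}+|z|^{p_2-1},\qquad 1+\frac2d<p_1\leq p_2<1+\frac{\min(d,4)}{d-2}.
\end{equation}
The equation
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u+F(u)=0
\end{equation}
has a local flow $S(t)$ on $H^1(\RR^d)$. With $\rho=|u|^2$, $\bj=\Im(\bar u\nabla u)$ and $G(s)=\int_0^sg$, it conserves
\begin{equation*}
M=\int\rho,\qquad P=\int\bj,\qquad E=\int\big(|\nabla u|^2-G(\rho)\big).
\end{equation*}
A \emph{soliton} is a function $Q=e^{i\xi\cdot x}\varphi$, where $\xi\in\RR^d$ and $\varphi\in H^1\setminus\{0\}$ solves $\Delta\varphi+F(\varphi)=\omega\varphi$ for some $\omega\in\RR$. Under \eqref{eq:nls}, it keeps its shape and travels with velocity $2\xi$.

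We perturb \eqref{eq:nls} by impulses of a random real potential. Let $X$ be the closure of $C_c^\infty(\RR^d;\RR)$ in $H^1\cap W^{1,\infty}$. Given $u\in H^1$, define linear forms on $X$ by
\begin{equation}\label{eq:ell}
\ell_0(V)=\int\bj\cdot\nabla V,\qquad \ell_k(V)=\int\rho\,\partial_kV,\quad 1\leq k\leq d.
\end{equation}
Multiplying $u$ by $e^{iV}$ preserves $M$, adds $\ell_k(V)$ to $P_k$, and adds $2\ell_0(V)+\int\rho|\nabla V|^2$ to $E$. For $\bV=(V_0,\dots,V_d)\in X^{d+1}$, set
\begin{equation}\label{eq:theta}
\Phi=\det\begin{pmatrix}V_0&\cdots&V_d\\ \ell_1(V_0)&\cdots&\ell_1(V_d)\\ \vdots&&\vdots\\ \ell_d(V_0)&\cdots&\ell_d(V_d)\end{pmatrix},\qquad
\theta(u,\bV)=-\frac{2\ell_0(\Phi)}{\int\rho|\nabla\Phi|^2}\,\Phi,
\end{equation}
with $\theta=0$ if the denominator vanishes. Then $\ell_k(\Phi)=0$ for $k\geq1$, and $u\mapsto e^{i\theta(u,\bV)}u$ is an involution that preserves $M$, $P$ and $E$. It is the analogue of an elastic collision. For generic $\bV$, the phase $\theta$ is the only non-zero combination of $V_0,\dots,V_d$ that can be compatible with the conservation laws.

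Fix a rate $\lambda>0$, a size $\delta>0$, a dead time $T_*\geq0$, and a probability measure $\nu$ with full support in $X$ (for instance, the law of a non-degenerate Gaussian Schwartz function). Let $\tau_1<\tau_2<\cdots$ be a Poisson process of rate $\lambda$, and let $\tau_0=0$. For $f\in H^1\setminus\{0\}$, consider
\begin{equation}\label{eq:main}
\begin{cases}
i\partial_t\Psi+\Delta\Psi+F(\Psi)=0,&\tau_{k-1}<t<\tau_k,\\
\Psi(\tau_k)=e^{i\theta_k}\Psi(\tau_k-),&k\geq1,\\
\Psi(0)=f.
\end{cases}
\end{equation}
At time $\tau_k$, we draw a point $Y_k$ with density $|\Psi(\tau_k-)|^2/M$ and, independently, $\bV_k$ with law $\nu^{\otimes(d+1)}$. We put
\begin{equation*}
\theta_k=\theta\big(\Psi(\tau_k-),\bV_k(\cdot-Y_k)\big)
\end{equation*}
if this function has norm less than $\delta$ in $X$ and $\tau_k-\tau_{k-1}>T_*$. Otherwise we put $\theta_k=0$. This defines $\Psi$ up to a possible blow-up time, and $M$, $P$ and $E$ are conserved pathwise.

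Let $\gG$ be the event that $\Psi$ is global and $\sup_{t\geq0}\|\Psi(t)\|_{H^1}<\infty$. On $\gG$, a \emph{limit profile} is a weak limit in $H^1$ of $\Psi(t_n,\cdot+y_n)$, for any $t_n\to+\infty$ and any $y_n\in\RR^d$. Our main result identifies all of them.

\begin{thm}\label{th:main}
Assume \eqref{eq:F}, and let $f$, $\lambda$, $\delta$, $T_*$ and $\nu$ be arbitrary as above. Almost surely on $\gG$, every non-zero limit profile of $\Psi$ is a soliton.
\end{thm}

This leads to a decomposition of the solution at all large times. For a finite, possibly empty, family $\qQ=(Q_j)$ of solitons, we write $\sum\qQ=\sum_jQ_j$ and measure its overlap by
\begin{equation*}
\iI(\qQ)=\sum_{j\neq k}\int\big(|Q_j|+|\nabla Q_j|\big)\big(|Q_k|+|\nabla Q_k|\big).
\end{equation*}

\begin{prop}\label{pr:decomposition}
Almost surely on $\gG$, there are finite families of solitons $\qQ(t)$ with $\sum_{Q\in\qQ(t)}\|Q\|_{H^1}^2\leq\sup_s\|\Psi(s)\|_{H^1}^2$ such that
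\begin{equation*}
\lim_{t\to+\infty}\Big(\big\|\Psi(t)-{\textstyle\sum}\qQ(t)\big\|_{L^q}+\iI(\qQ(t))\Big)=0,\qquad 2<q<\frac{2d}{d-2}.
\end{equation*}
If $E(f)<|P(f)|^2/M(f)$, then $\liminf_t\|\sum\qQ(t)\|_{L^q}>0$. Moreover, the jumps $\Psi(\tau_k)-\Psi(\tau_k-)$ tend to zero in $L^2$.
\end{prop}

In higher dimensions, we also identify the remainder in the energy space.

\begin{thm}\label{th:high}
Assume in addition that $d\geq5$, $p_1>1+\frac4d$ and $T_*>0$. Almost surely on $\gG$, there is $f_+\in H^1$ such that the families $\qQ(t)$ can be chosen of bounded cardinality and with
\begin{equation*}
\lim_{t\to+\infty}\big\|\Psi(t)-e^{it\Delta}f_+-{\textstyle\sum}\qQ(t)\big\|_{H^1}=0.
\end{equation*}
\end{thm}

\begin{rem}
If $G(|z|^2)\leq C(|z|^2+|z|^{p+1})$ for some $1<p<1+\frac4d$, then the conservation laws and the Gagliardo--Nirenberg inequality show that $\gG$ is the sure event. So Theorem~\ref{th:main} applies to all $H^1$ data for $F=|u|^{p-1}u$ with $1+\frac2d<p<1+\frac4d$, and for the saturated nonlinearity $F=|u|^2u/(1+|u|^2)$. The latter is also covered by Theorem~\ref{th:high}. For the focusing cubic equation in $d=3$, Theorem~\ref{th:main} describes the bounded solutions.
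\end{rem}

\begin{rem}
Solitons are exact solutions of \eqref{eq:main}. This is forced by the conservation laws. Indeed, $\ell_0=\sum_k\xi_k\ell_k$ for a soliton, so any phase $V\in X$ that preserves $P$ and $E$ has $\int\rho|\nabla V|^2=0$.
\end{rem}

\begin{rem}
Our results are about \eqref{eq:main}. They do not prove soliton resolution for \eqref{eq:nls} itself, and they do not cover Brownian noise. We obtain no rate. We also do not show that the number or the parameters of the solitons converge, and the solitons need not be ground states.
\end{rem}

\subsection{Background and motivation}

For the linear Schr\"odinger equation in $d\geq3$ with a small noise $\delta V(x)\dot B(t)$, Fan and Xu \cite{FX} obtained the free dispersive decay. Their aim was the long time behaviour of nonlinear equations whose noise does not die out in time. Scattering for the defocusing mass-critical equation in $d=3$ with such a noise was then proved in \cite{FXZ}. For noises that decay in time, see \cite{HRZ} for scattering and \cite{RSZ} for the construction of multi-solitons.

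In the focusing case, the central question is the soliton resolution conjecture, which predicts that generic global solutions split into solitons and radiation. The noise of \cite{FX} is not suited to this question. It injects energy at the rate $\delta^2\int|\nabla V|^2|\Psi|^2$, and solitons cease to be solutions. We therefore keep a small, persistent and real random potential, but require it to respect the conservation laws.

Without noise, the conjecture is known for some integrable equations \cite{BJM,GGM} and for radial energy-critical waves \cite{DKM,JL}. For non-integrable equations of the form \eqref{eq:nls} with large data it is open; see \cite{SW,HJW} for recent partial results. The closest one to ours is due to Tao \cite{Tao}. For $d\geq5$ and $1+\frac4d<p<1+\frac4{d-2}$, he showed that bounded solutions split into a free wave and boundedly many separating profiles taken from a concentration-compact attractor. What remains open there is whether these profiles are solitons. Theorem~\ref{th:high} gives such a decomposition for \eqref{eq:main}, with profiles that are solitons.

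Two other approaches to the conjecture are related to ours. One adds damping, as was done for the Klein--Gordon equation in \cite{Feireisl,CMY}, and uses the energy as a Lyapunov function. This is not available here, since the energy is constant. The other is statistical. Chatterjee \cite{Chatterjee} proved that discrete microcanonical measures concentrate on the ground state in a continuum limit. Hannani and Olla \cite{HO} coupled the discrete one-dimensional equation to a heat bath, and obtained the ground state in a limit of large time, small mesh and low temperature. Theorem~\ref{th:main} instead concerns individual trajectories on $\RR^d$, with all parameters fixed.

The idea of adding a weak noise that preserves the classical conservation laws comes from the theory of hydrodynamic limits \cite{OVY}. Phase moves at Poisson times that conserve mass and energy have been used for lattice Schr\"odinger chains \cite{Iubini}, and \eqref{eq:theta} is a Galilean covariant version of them in the continuum.

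\subsection{Outline of the proof}

The proof of Theorem~\ref{th:main} has four steps. First, the nonlinearity and the kicks have an integrable effect on the overlap of $\Psi$ with a free wave. As in \cite{FX}, this is where $d\geq3$ is needed. It follows that limit profiles, evolved by \eqref{eq:nls}, emit no radiation. Second, a state that recurs infinitely often is also kicked infinitely often in every possible way, so the set of limit profiles is invariant under kicks. This principle goes back to Ruelle \cite{Ruelle}.

Third, if the forms $\ell_0,\dots,\ell_d$ of a state are independent, then an arbitrarily small kick moves a fixed amount of energy to arbitrarily high frequency, and this energy escapes. So the forms are dependent along the evolution of a limit profile, which means that its modulus is constant in a moving frame. Finally, we show that only solitons have this property. This last step plays the role that the Titchmarsh theorem plays in \cite{KK}. For Theorem~\ref{th:high}, we add the double Duhamel argument of \cite{Tao}.

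Besides the dispersive, Strichartz \cite{KT} and local smoothing \cite{CS} estimates for $e^{it\Delta}$, we use two standard results. Write $2^*=\frac{2d}{d-2}$, and let $\bB_K$ be the closed ball of radius $K$ in $H^1$.

\begin{prop}[Local theory \cite{Kato,Cazenave,KT}]\label{pr:local}
For each $K$ there is $T>0$ such that all data in $\bB_K$ give solutions of \eqref{eq:nls} in $C([-T,T];H^1)\cap C^1([-T,T];H^{-1})$. They depend continuously on the data, conserve $M$, $P$ and $E$, and are bounded in $L_t^\infty H^1\cap L_t^2W^{1,2^*}$ in terms of $K$. Solutions are unique in $L_t^\infty H^1$.
\end{prop}

\begin{prop}[Profile decomposition \cite{Gerard,HK}]\label{pr:profile}
Let $u_n\in\bB_K$. Along a subsequence, there are finitely or countably many non-zero $Q_j\in H^1$ and points $x_{j,n}$ such that $u_n(\cdot+x_{j,n})\wto Q_j$, $|x_{j,n}-x_{k,n}|\to\infty$ for $j\neq k$, $\sum_j\|Q_j\|_{H^1}^2\leq K^2$, and
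\begin{equation*}
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u_n-\sum_{j\leq J}Q_j(\cdot-x_{j,n})\Big\|_{L^q}=0,\qquad 2<q<2^*.
\end{equation*}
\end{prop}

We also use two classical elliptic facts. Solitons are continuous, by the usual bootstrap. An $H^1_{\rm loc}$ solution of $\Delta h=bh$ with $b$ locally bounded is zero if it vanishes on a ball.

\subsection*{Organisation of the article}

Section~\ref{sec:decomposition} deduces Proposition~\ref{pr:decomposition} from Theorem~\ref{th:main}. Section~\ref{sec:preliminary} collects the dispersive and probabilistic lemmas. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{th:high} in Section~\ref{sec:high}.

\subsection*{Notation}

We write $\scal r=1+|r|$, $\scal{u,v}=\int u\bar v$, and $\wto$ for weak convergence in $H^1$. Dot products of complex vectors are bilinear. We set
\begin{equation*}
\alpha=\frac d2\min(p_1-1,1)>1,\qquad\Sigma(t)=\sum_{\tau_k>t}\scal{\tau_k-t}^{-\alpha}.
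\end{equation*}
Almost surely, $\Sigma(t)$ is finite for all $t$. The natural filtration of the clock and the draws is $(\fF_t)$. Let $\gG_K$ be the event that $\Psi(t)\in\bB_K$ for all $t\geq0$. Since $\gG=\bigcup_{K\in\NN}\gG_K$, we fix $K$ and let constants depend on $d$, $F$, $K$ and $\delta$. On $\gG_K$, the Cauchy--Schwarz inequality shows that the jumps $Z_k=(e^{i\theta_k}-1)\Psi(\tau_k-)$ satisfy
\begin{equation}\label{eq:jump}
\|Z_k\|_{W^{1,1}}+\|Z_k\|_{H^1}\lesssim1.
\end{equation}
Finally, $\Lambda$ is the set of limit profiles, and $\Lambda_0\subset\Lambda$ consists of those obtained along integer times $t_n$.

\section{Proof of Proposition~\ref{pr:decomposition}}\label{sec:decomposition}

Fix a realisation for which the conclusion of Theorem~\ref{th:main} holds, and fix $q\in(2,2^*)$. In this section, let $K=\sup_s\|\Psi(s)\|_{H^1}$. Let $\mathbf d(t)$ be the infimum of $\|\Psi(t)-\sum\qQ\|_{L^q}+\iI(\qQ)$ over finite families of solitons with $\sum\|Q_j\|_{H^1}^2\leq K^2$.

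Given $t_n\to\infty$, apply Proposition~\ref{pr:profile} to $\Psi(t_n)$. All the profiles are solitons. For fixed $J$, the overlap of $(Q_j(\cdot-x_{j,n}))_{j\leq J}$ tends to zero. Hence $\mathbf d(t_n)\to0$ along a subsequence, and so $\mathbf d(t)\to0$. We take for $\qQ(t)$ an almost minimising family. Since $\|\sum\qQ\|_{H^1}^2\leq K^2+\iI(\qQ)$, the other values of $q$ follow by interpolation.

By Cauchy--Schwarz, $\int|\nabla\Psi|^2\geq|P|^2/M$, and therefore $\int G(|\Psi(t)|^2)\geq|P|^2/M-E$. If the right hand side is positive, then \eqref{eq:F} and interpolation bound $\|\Psi(t)\|_{L^q}$ from below. This gives the second claim.

For the jumps, take any $k_n\to\infty$ and $y_n\in\RR^d$. Along a subsequence, $\Psi(\tau_{k_n}-,\cdot+y_n)\wto Q$, and $\theta_{k_n}(\cdot+y_n)$ converges locally uniformly to a Lipschitz function $\theta\in L^2$. Both $Q$ and $e^{i\theta}Q$ belong to $\Lambda$. If $Q\neq0$, they are solitons, say $e^{i\xi\cdot x}\varphi$ and $e^{i\xi'\cdot x}\varphi'$. Then $\varphi'=e^{i\vartheta}\varphi$ with $\vartheta=\theta+(\xi-\xi')\cdot x$.

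The currents of $\varphi$ and $\varphi'$ are divergence free, so $\dv(|\varphi|^2\nabla\vartheta)=0$. Let $\chi$ be a smooth cut-off equal to $1$ near the origin. Testing against the uniformly Lipschitz functions $\chi(x/R)\vartheta$ and letting $R\to\infty$ gives $\int|\varphi|^2|\nabla\vartheta|^2=0$. Thus $\varphi'=c\varphi$ on some ball where $\varphi\neq0$, and the two frequencies $\omega$ agree. By unique continuation, $\varphi'=c\varphi$ everywhere and $\{\varphi\neq0\}$ is dense. So $\vartheta$ is constant, and $\theta\in L^2$ forces $\theta=0$.

In all cases $Z_{k_n}(\cdot+y_n)\wto0$. Proposition~\ref{pr:profile} then gives $Z_k\to0$ in $L^q$, and interpolation with \eqref{eq:jump} gives $Z_k\to0$ in $L^2$.\qed

\section{Preliminary bounds}\label{sec:preliminary}

A solution of \eqref{eq:nls} that stays in $\bB_K$ has $\partial_tu$ bounded in $H^{-1}$. Hence
\begin{equation}\label{eq:holder}
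\|u(t)-u(s)\|_{L^2}^2\lesssim|t-s|.
\end{equation}
Our first lemma is the weak continuity of the flow.

\begin{lem}\label{le:weak}
Let $u_n\wto u$ and $t_n\to t$ in $[0,\infty)$. Suppose that $S(s)u_n\in\bB_K$ for $0\leq s\leq t_n$. Then $S(s)u$ exists and lies in $\bB_K$ for $0\leq s\leq t$, and $S(t_n)u_n\wto S(t)u$.
\end{lem}
\begin{proof}
By Proposition~\ref{pr:local}, the solutions extend with a uniform $H^1$ bound to a common interval $[0,t+\eta]$. By \eqref{eq:holder} and Rellich's theorem, they are precompact in $C([0,t+\eta];L^q_{\rm loc})$ for $q<2^*$. Any limit is an $L_t^\infty H^1$ solution with data $u$, so it equals $S(\cdot)u$. The bound follows from lower semicontinuity of the norm.
\end{proof}

\begin{lem}\label{le:decay}
For $u\in\bB_K$ and $\phi\in\sS(\RR^d)$, we have
\begin{equation*}
\|m(u)e^{it\Delta}\phi\|_{L^2}\lesssim_\phi\scal t^{-\alpha}.
\end{equation*}
If $u_n\in\bB_K$ tends to zero in $L^2_{\rm loc}$, then $\|m(u_n)\phi\|_{L^2}\to0$.
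\end{lem}
\begin{proof}
Let $p\in\{p_1,p_2\}$. By H\"older's inequality,
\begin{equation*}
\big\||u|^{p-1}\psi\big\|_{L^2}\leq
\begin{cases}
\|u\|_{L^2}^{p-1}\|\psi\|_{L^{2/(2-p)}},&p\leq2,\\
\|u\|_{L^{2(p-1)}}^{p-1}\|\psi\|_{L^\infty},&p>2,
\end{cases}
\end{equation*}
and $2(p-1)<2^*$ by \eqref{eq:F}. For $\psi=e^{it\Delta}\phi$, the dispersive estimate gives the rates $d(p-1)/2$ and $d/2$ respectively. For the second claim, $m(u_n)\to0$ in $L^2_{\rm loc}$, and the same inequalities control the contribution of $\{|x|>R\}$.
\end{proof}

We can now extract the radiation of $\Psi$, in the same way as in \cite{Tao}.

\begin{lem}\label{le:radiation}
Almost surely on $\gG_K$, there is $f_+\in\bB_K$ such that $e^{-it\Delta}\Psi(t)\wto f_+$. The difference $U(t)=\Psi(t)-e^{it\Delta}f_+$ satisfies
\begin{equation}\label{eq:cook}
\big|\scal{U(t+T),e^{iT\Delta}\phi(\cdot-y)}\big|\lesssim_\phi\scal T^{1-\alpha}+\Sigma(t)
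\end{equation}
for all $t,T\geq0$, $y\in\RR^d$ and $\phi\in\sS(\RR^d)$.
\end{lem}
\begin{proof}
Consider $s\mapsto\scal{\Psi(t+s),e^{is\Delta}\phi(\cdot-y)}$. Between kicks, its derivative is $i\scal{F(\Psi(t+s)),e^{is\Delta}\phi(\cdot-y)}$. This is $O(\scal s^{-\alpha})$ by Lemma~\ref{le:decay}, since $|F(z)|\lesssim m(z)|z|$. By \eqref{eq:jump} and $\alpha\leq d/2$, its jump at $s=\tau_k-t$ is $O(\scal{\tau_k-t}^{-\alpha})$. So the function has a limit at infinity. Taking $t=0$ gives $f_+$, and integrating over $(T,\infty)$ gives \eqref{eq:cook}.
\end{proof}

By density and dispersion, $e^{it\Delta}f_+\to0$ in $L^q$ for $2<q<2^*$. So $U$ and $\Psi$ have the same limit profiles.

Let $\nN_K$ be the set of \emph{non-radiating} data. These are the $u$ for which $S(t)u$ exists and lies in $\bB_K$ for all $t\geq0$, and $e^{-it\Delta}S(t)u\wto0$ as $t\to+\infty$. Such data cannot contain a fast wave packet.

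\begin{lem}\label{le:fast}
If $u_N\in\nN_K$ for all large $N\in\NN$, then $\scal{\partial_1u_N,e^{iNx_1}\phi}\to0$ for every $\phi\in\sS(\RR^d)$.
\end{lem}
\begin{proof}
Let $z_N(t,x)=(S(t)u_N)(x+2Nte_1)$. We use Duhamel's formula from $t=+\infty$, the bound $|\partial_1F(u)|\lesssim m(u)|\nabla u|$, and the identity $|e^{it\Delta}(e^{iNx_1}\phi)|(x)=|e^{it\Delta}\phi|(x-2Nte_1)$. They give
\begin{equation}\label{eq:fast}
\big|\scal{\partial_1u_N,e^{iNx_1}\phi}\big|\lesssim\int_0^\infty\|m(z_N(t))e^{it\Delta}\phi\|_{L^2}\dd t.
\end{equation}
On an interval $I$ of length $\eta$, we compare $S(t)u_N$ with its value at the left endpoint. A fixed point $x$ satisfies $|x-2Nte_1|<R$ for a set of times of measure at most $R/N$. So \eqref{eq:holder} gives
\begin{equation*}
\int_I\int_{|x|<R}|z_N|^2\lesssim\eta^2+R/N.
\end{equation*}
Taking $\eta=N^{-1/2}$ and summing over intervals shows that $z_N\to0$ in $L^2_{\rm loc}([0,\infty)\times\RR^d)$. Hence every subsequence has a further one along which $z_N(t)\to0$ in $L^2_{\rm loc}$ for almost every $t$. By Lemma~\ref{le:decay} and dominated convergence, the right hand side of \eqref{eq:fast} tends to zero.
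\end{proof}

The randomness is used through the following standard conditional Borel--Cantelli lemma.

\begin{lem}\label{le:BC}
Let $(\hH_n)$ be a filtration, $A_n\in\hH_n$ and $C_n\in\hH_\infty$. Suppose that $\PP(C_n|\hH_n)\geq c>0$ on $A_n$. Almost surely, if infinitely many $A_n$ occur, then infinitely many $A_n\cap C_n$ occur.
\end{lem}
\begin{proof}
Let $D_k=\bigcup_{n\geq k}(A_n\cap C_n)$. Then $\PP(D_k|\hH_n)\geq c$ on $A_n$ for $n\geq k$. On the other hand, $\PP(D_k|\hH_n)\to\mathbf 1_{D_k}$ almost surely, by L\'evy's zero--one law.
\end{proof}

In particular, whatever happens infinitely often also happens just before a long period without kicks.

\begin{lem}\label{le:quiet}
Let $B\subset[0,\infty)\times H^1$ be open and $0<\eps<1$. Almost surely on $\gG_K$, if $(t,\Psi(t))\in B$ for an unbounded set of times, then this also holds for an unbounded set of times with $\Sigma(t)\leq\eps$.
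\end{lem}
\begin{proof}
Let $\sigma_0<\sigma_1<\cdots$ enumerate the non-negative integers together with the $\tau_k$. These are stopping times, with $\sigma_{n+1}\leq\sigma_n+1$. Let $A_n\in\fF_{\sigma_n}$ be the event that $S(s)\Psi(\sigma_n)$ is defined and $(\sigma_n+s,S(s)\Psi(\sigma_n))\in B$ for some rational $s\in[0,1]$. Since $B$ is open, the hypothesis implies that infinitely many $A_n$ occur.

Let $C_n=\{\Sigma(\sigma_n)\leq2^{-\alpha}\eps\}$. By the strong Markov property of the clock, $\PP(C_n|\fF_{\sigma_n})=\PP(\Sigma(0)\leq2^{-\alpha}\eps)$. This is positive. Indeed, $(0,R]$ contains no $\tau_k$ with probability $e^{-\lambda R}$, and the independent contribution of $(R,\infty)$ has mean $O(R^{1-\alpha})$.

On $C_n$, there is no $\tau_k$ in $(\sigma_n,\sigma_n+1]$. So for $s\in[0,1]$ we have $\Psi(\sigma_n+s)=S(s)\Psi(\sigma_n)$ and $\Sigma(\sigma_n+s)\leq2^\alpha\Sigma(\sigma_n)\leq\eps$. Lemma~\ref{le:BC} completes the proof.
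\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

Fix a countable family $\oO$ of weakly open subsets of $H^1$ which induces a base of the weak topology on every ball. For $O\in\oO$, let $\widetilde O$ be the union of all spatial translates of $O$. It is open in $H^1$.

\subsection{Limit profiles do not radiate}

\begin{lem}\label{le:nonradiating}
Almost surely on $\gG_K$, we have $\Lambda\subset\nN_K$. Moreover, for each $v\in\Lambda$ there is $s\in[0,1]$ with $S(s)v\in\Lambda_0$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{le:quiet} to the countably many sets $[0,\infty)\times\widetilde O$ and to all $\eps=1/n$, $n\geq2$. Outside one null set, each $v\in\Lambda$ is then the weak limit of a sequence $\Psi(t_n,\cdot+y_n)$ with $t_n\to\infty$ and $\Sigma(t_n)\to0$.

For fixed $T$ and large $n$, there is no kick in $(t_n,t_n+T]$. By Lemma~\ref{le:weak}, $S(T)v$ exists, lies in $\bB_K$, and is the weak limit of $\Psi(t_n+T,\cdot+y_n)$. Passing to the limit in \eqref{eq:cook} gives
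\begin{equation*}
|\scal{S(T)v,e^{iT\Delta}\phi}|\lesssim_\phi\scal T^{1-\alpha},
\end{equation*}
so $v\in\nN_K$. Finally, $\lceil t_n\rceil-t_n\to s$ along a subsequence, and Lemma~\ref{le:weak} gives $S(s)v\in\Lambda_0$.
\end{proof}

\subsection{Invariance under kicks}

We call $\bV$ \emph{admissible} for $w$ if the denominator in \eqref{eq:theta} is positive and $\|\theta(w,\bV)\|_X<\delta$.

Suppose that $w_n\wto w$ and $\bV_n\to\bV$ in $X^{d+1}$, with $\bV$ admissible for $w$. Gradients of elements of $X$ are continuous and vanish at infinity, so $w_n\nabla V_{n,k}\to w\nabla V_k$ strongly in $L^2$. Hence all the integrals in \eqref{eq:theta} converge, and
\begin{equation}\label{eq:kick_continuity}
\theta(w_n,\bV_n)\to\theta(w,\bV)\ \text{ in }X,\qquad e^{i\theta(w_n,\bV_n)}w_n\wto e^{i\theta(w,\bV)}w.
\end{equation}
In particular, $\bV_n$ is admissible for $w_n$ when $n$ is large.

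\begin{lem}\label{le:invariance}
Almost surely on $\gG_K$, the following holds. If $v\in\Lambda_0$, $s>T_*$, $w=S(s)v$, and $\bV$ is admissible for $w$, then $e^{i\theta(w,\bV)}w\in\Lambda$.
\end{lem}
\begin{proof}
For $O',O\in\oO$ and $n\in\NN$, define the events
\begin{equation*}
A_n=\{\Psi(n)\in\bB_K\cap\widetilde{O'}\},\qquad C_n=\gG_K^c\cup\{\Psi(t)\in\widetilde O\text{ for some }t\geq n\}.
\end{equation*}
Say that $O'$ \emph{leads to} $O$ if there is $c>0$ such that $\PP(C_n|\fF_n)\geq c$ on $A_n$ for all $n$. This is a deterministic property of the pair, and there are countably many pairs. By Lemma~\ref{le:BC}, the following therefore holds on $\gG_K$ outside one null set: if $O'$ meets $\Lambda_0$ and leads to $O$, then $\Psi$ visits $\widetilde O$ at arbitrarily large times.

It remains to prove a deterministic claim. Let $v\in\nN_K$, let $s$, $w$ and $\bV$ be as in the statement, and let $O\in\oO$ contain $e^{i\theta(w,\bV)}w$. We claim that some $O'\ni v$ leads to $O$.

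Choose $R$ and $c_0>0$ with $\int_{|x|<R}|w|^2>c_0$. By Lemma~\ref{le:weak}, Rellich's theorem and \eqref{eq:kick_continuity}, there are $O'\ni v$, an open interval $I\subset(T_*,\infty)$ containing $s$, and an open set $\vV\ni\bV$ with the following property. Whenever $v'\in O'$, $s'\in I$, $\bV'\in\vV$, and $S(\cdot)v'$ stays in $\bB_K$ on $[0,s']$, the state $w'=S(s')v'$ satisfies
\begin{equation*}
\int_{|x|<R}|w'|^2>c_0,\qquad \bV'\text{ is admissible for }w',\qquad e^{i\theta(w',\bV')}w'\in O.
\end{equation*}

On $A_n$, choose an $\fF_n$-measurable point $y$ with $\Psi(n,\cdot+y)\in O'$. With conditional probability $\int_I\lambda e^{-\lambda r}\dd r$, the first point $\tau_k$ after $n$ lies in $n+I$, and then $\tau_k-\tau_{k-1}>T_*$. If $\Psi$ has left $\bB_K$ before $\tau_k$, then $C_n$ occurs. Otherwise $|Y_k-y|<R$ with probability at least $c_0/M(f)$. Given this, $\bV_k(\cdot-Y_k+y)\in\vV$ with probability at least
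\begin{equation*}
\inf_{|z|\leq R}\nu^{\otimes(d+1)}\{\bV':\bV'(\cdot-z)\in\vV\}.
\end{equation*}
The function of $z$ here is positive because $\nu$ has full support, and it is lower semicontinuous by Fatou's lemma. So the infimum is positive. When all these events occur, $\Psi(\tau_k)\in\widetilde O$, because \eqref{eq:theta} commutes with translations. This proves the claim.
\end{proof}

\subsection{Kicks that produce radiation}

We call $w\in H^1\setminus\{0\}$ \emph{balanced} if its forms $\ell_0,\dots,\ell_d$ are linearly dependent on $C_c^\infty$. Suppose that $c_0\ell_0+\sum_kc_k\ell_k=0$. Testing against $x_k\chi(x/R)$ and letting $R\to\infty$ gives $c_0P_k+c_kM=0$. So $c_0\neq0$ in any non-trivial relation, and a balanced state satisfies
\begin{equation}\label{eq:balanced}
\dv(\bj-\xi\rho)=0,\qquad\xi=P/M.
\end{equation}

\begin{lem}\label{le:radiate}
If $w\neq0$ is not balanced, then there is an admissible $\bV$ such that $e^{i\theta(w,\bV)}w\notin\nN_K$.
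\end{lem}
\begin{proof}
Choose $W_0,\dots,W_d\in C_c^\infty$ with $\ell_k(W_l)=\delta_{kl}$, and a real $\chi\in C_c^\infty$ with $\int\rho\chi^2>0$. Let $h_N=N^{-1}\chi\sin(Nx_1)$. These functions are bounded in $X$, and $\ell_k(h_N)\to0$ for $0\leq k\leq d$ by the Riemann--Lebesgue lemma.

For $0<\eps<1$, take $\bV_N=(\eps W_0+h_N,W_1,\dots,W_d)$. Then \eqref{eq:theta} gives
\begin{equation*}
\Phi_N=\eps W_0+h_N-\sum_{k=1}^d\ell_k(h_N)W_k,\qquad\theta(w,\bV_N)=b_N\Phi_N,
\end{equation*}
where
\begin{equation*}
b_N\to b=-\frac{2\eps}{\eps^2\int\rho|\nabla W_0|^2+\frac12\int\rho\chi^2}\neq0.
\end{equation*}
We have $|b|\leq4\eps/\int\rho\chi^2$, and $\Phi_N$ is bounded in $X$ uniformly in $N$ and $\eps$. So we can fix $\eps$ such that $\bV_N$ is admissible for all large $N$.

Put $w_N=e^{ib_N\Phi_N}w$ and $w_\infty=e^{ib\eps W_0}w$. Then
\begin{equation*}
\partial_1w_N=\partial_1w_\infty+ib\,\chi\cos(Nx_1)\,w_\infty+o(1)\quad\text{in }L^2,
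\end{equation*}
and hence $\scal{\partial_1w_N,e^{iNx_1}\phi}\to\frac{ib}2\scal{\chi w_\infty,\phi}$. This limit is non-zero for a suitable $\phi\in\sS(\RR^d)$. By Lemma~\ref{le:fast}, infinitely many $w_N$ lie outside $\nN_K$.
\end{proof}

\subsection{Rigidity}

The last ingredient is deterministic.

\begin{prop}\label{pr:rigidity}
Suppose that $u(t)=S(t)u_0$ exists, is bounded in $H^1$, and is balanced for all $t\geq0$. Then $u_0$ is a soliton.
\end{prop}

Formally, the time derivative of the phase of $u$ is harmonic for the weight $\rho$, and so it is constant. Since $u$ is only in $H^1$ and may vanish, we avoid the phase and use complex times instead.

\begin{proof}
\emph{Step 1: a linear equation.} The vector $\xi$ in \eqref{eq:balanced} is conserved. After a Galilean transformation, we may assume that $\xi=0$. Then $\partial_t\rho=-2\dv\bj=0$, so $a=|u(t)|\in H^1$ does not depend on $t$.

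Let $W=g(a^2)$. For each $\eta>0$ we have $|W|\leq\eta a^{4/(d-2)}+C_\eta$. So for large $\beta$, the operator $A=-\Delta-W+\beta\geq1$ is self-adjoint with form domain $H^1$. Put
\begin{equation*}
w(z)=e^{-izA}u_0,\qquad\Im z\leq0.
\end{equation*}
This $H^1$-valued function is continuous, and is holomorphic for $\Im z<0$. For $t\geq0$ we have $w(t)=e^{-i\beta t}u(t)$.

The forward orbit of $w$ is bounded in $H^1$ and has a fixed modulus, so it is precompact in $L^2$. This has two consequences. First, $u_0$ lies in the pure point subspace of $A$, by Wiener's theorem. Second, $w(t_n)\to u_0$ in $L^2$ for some $t_n\to+\infty$, so that $|w(t)|=a$ for every $t\in\RR$. Since $A\geq0$,
\begin{equation*}
w(t-is)=\int_\RR\frac{s}{\pi(s^2+r^2)}\,w(t+r)\dd r,\qquad s>0,
\end{equation*}
and therefore $|w(z)|\leq a$ almost everywhere, for every $z$.

\smallskip\noindent
\emph{Step 2: a weighted derivative.} From now on, functions are defined on $\{a>0\}$ and extended by zero. Recall that the gradient of an $H^1$ function vanishes almost everywhere on its zero set. Let $\dD$ be the set of bounded $\psi$ with $a\psi\in H^1$, and put
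\begin{equation*}
D\psi=\nabla(a\psi)-\psi\nabla a\in L^2.
\end{equation*}
For $\psi_1,\psi_2\in\dD$, differentiate $(a\psi_1)(a\psi_2)/(a+\eps)$ and let $\eps\to0$. Dominated convergence shows that $\psi_1\psi_2\in\dD$ and $D(\psi_1\psi_2)=\psi_1D\psi_2+\psi_2D\psi_1$.

Let $\Theta(z)=w(z)/a\in\dD$, so that $|\Theta(z)|\leq1$. For $h\in L^2$, the map $z\mapsto\Theta(z)h\in L^2$ is continuous up to the real axis, by dominated convergence. Also $\int\Theta(z)ah$ is holomorphic, and the products $ah$ are dense in $L^1(\{a>0\})$. So $\Theta$ is holomorphic with values in $L^\infty$. It follows that $D\Theta=\nabla w-\Theta\nabla a$ is holomorphic with values in $L^2$, and continuous up to the real axis.

\smallskip\noindent
\emph{Step 3: a Wronskian identity.} Let $t$ and $\psi\in\dD$ be real. The function $\psi w(t)$ is continuous in $t$ with values in $H^1$, and its gradient is $\psi\nabla w+\Theta D\psi$. Since $|w|=a$,
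\begin{equation*}
\Re\scal{w(t+s)-w(t),\psi(w(t+s)+w(t))}=0.
\end{equation*}
Dividing by $s$ and letting $s\to0$ gives $\Im\scal{Aw,\psi w}=0$, that is, $\int\Im(\bar\Theta D\Theta)\cdot D\psi=0$. Moreover, $2\Re(\bar\Theta D\Theta)=D|\Theta|^2=0$ at real times. Hence
\begin{equation*}
\int\bar\Theta(t)D\Theta(t)\cdot D\psi=0
\end{equation*}
for all real $\psi\in\dD$, and so for all complex ones. Replacing $\psi$ by $\Theta(t)^2\psi$, we get
\begin{equation}\label{eq:holomorphic}
\int\Big(2\psi\,D\Theta(z)\cdot D\Theta(z)+\Theta(z)\,D\Theta(z)\cdot D\psi\Big)=0
\end{equation}
for real $z$. For fixed $\psi$, the left hand side is holomorphic in $z$ and continuous up to the real axis. So \eqref{eq:holomorphic} holds for all $\Im z\leq0$.

Now choose $\psi=\bar\Theta(z)^2$, and write $Y=\bar\Theta(z)D\Theta(z)$. Then \eqref{eq:holomorphic} becomes $\int(Y\cdot Y+|Y|^2)=0$, whose real part is $2\int|\Re Y|^2=0$. Thus
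\begin{equation*}
\overline{\Theta(z')}\,D\Theta(z)+\Theta(z)\,\overline{D\Theta(z')}
\end{equation*}
vanishes when $z=z'$. It is holomorphic in $z$ and antiholomorphic in $z'$, so it vanishes identically. We let $z$ and $z'$ tend to real values $t$ and $s$, multiply by $a\Theta(s)^2$, and use $\Theta(s)^2\overline{D\Theta(s)}=-D\Theta(s)$. The result is
\begin{equation}\label{eq:wronskian}
w(s)\nabla w(t)=w(t)\nabla w(s),\qquad s,t\in\RR.
\end{equation}

\smallskip\noindent
\emph{Step 4: only one frequency is present.} Write $u_0=\sum_\kappa\varphi_\kappa$ with $A\varphi_\kappa=\kappa\varphi_\kappa$, the sum running over distinct eigenvalues. By the spectral theorem, $\frac1T\int_0^Te^{i\kappa t}w(t)\dd t\to\varphi_\kappa$ in $H^1$. Averaging \eqref{eq:wronskian} in $s$ and $t$ gives $\varphi_{\kappa'}\nabla\varphi_\kappa=\varphi_\kappa\nabla\varphi_{\kappa'}$. Taking the divergence and using the eigenvalue equations, we get $(\kappa-\kappa')\varphi_\kappa\varphi_{\kappa'}=0$.

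So the sets $\{\varphi_\kappa\neq0\}$ are disjoint up to null sets, and $|\varphi_\kappa|=a$ on the corresponding set. Consequently
\begin{equation*}
\Delta\varphi_\kappa+F(\varphi_\kappa)=(\beta-\kappa)\varphi_\kappa,
\end{equation*}
and each $\varphi_\kappa$ is continuous. If two of them were non-zero, one would vanish on a ball, contradicting unique continuation. Hence $u_0=\varphi_\kappa$ for a single $\kappa$.
\end{proof}

\subsection{Conclusion}

Fix a realisation in $\gG_K$ for which Lemmas~\ref{le:nonradiating} and~\ref{le:invariance} hold, and let $v\in\Lambda\setminus\{0\}$. Choose $s_0\in[0,1]$ with $v'=S(s_0)v\in\Lambda_0$. For $s>T_*$, every admissible kick sends $S(s)v'$ into $\Lambda$, and $\Lambda\subset\nN_K$. By Lemma~\ref{le:radiate}, $S(s)v'$ is balanced for all $s>T_*$. Proposition~\ref{pr:rigidity} shows that $S(T_*+1)v'$ is a soliton. By backward uniqueness for \eqref{eq:nls}, so is $v$. This proves Theorem~\ref{th:main}.\qed

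\section{Higher dimensions}\label{sec:high}

We now prove Theorem~\ref{th:high}. Its assumptions on $d$ and $p_1$ amount to $\alpha>2$. We fix $q\in(2,2^*)$, work on $\gG_K$, and take $f_+$ and $U$ from Lemma~\ref{le:radiation}.

We first note that there are no small solitons. Since $2\leq d(p-1)/2\leq2^*$ for $p\in\{p_1,p_2\}$, the norm $\|m(Q)\|_{L^{d/2}}$ is small when $\|Q\|_{H^1}$ is. For a soliton, the endpoint Strichartz estimate on $[0,T]$ reads
\begin{equation*}
T^{1/2}\|Q\|_{L^{2^*}}\lesssim\|Q\|_{L^2}+\|m(Q)\|_{L^{d/2}}\,T^{1/2}\|Q\|_{L^{2^*}}.
\end{equation*}
Letting $T\to\infty$ bounds $\|Q\|_{H^1}$ from below.

By Theorem~\ref{th:main} and Proposition~\ref{pr:profile}, every sequence $t_n\to\infty$ therefore has a subsequence along which
\begin{equation}\label{eq:finite}
U(t_n)=\sum_{j=1}^JQ_j(\cdot-x_{j,n})+r_n,\qquad r_n\to0\ \text{ in }L^q.
\end{equation}
Here the $Q_j$ are solitons, $J\lesssim1$, the centres separate, and $r_n$ is bounded in $H^1$. In particular,
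\begin{equation}\label{eq:orthogonal}
\scal{U(t_n),r_n}_{H^1}=\|r_n\|_{H^1}^2+o(1).
\end{equation}
By the argument of Section~\ref{sec:decomposition}, it suffices to prove that $r_n\to0$ in $H^1$. We need two lemmas, the first of which is the double Duhamel estimate of \cite{Tao} with kicks included.

\begin{lem}\label{le:double}
For $T\geq1$, we have
\begin{equation*}
\limsup_{t\to+\infty}\big|\scal{U(t+T),e^{iT\Delta}U(t)}_{H^1}\big|\lesssim_{T_*}T^{2-\alpha}.
\end{equation*}
\end{lem}
\begin{proof}
Let $\mu$ be Lebesgue measure plus a unit mass at each $\tau_k$ with $\theta_k\neq0$. Unit intervals have $\mu$-measure at most $2+1/T_*$. Put $\Gamma(\tau_k)=Z_k$ at the atoms and $\Gamma(s)=iF(\Psi(s))$ elsewhere, so that
\begin{equation*}
e^{-it\Delta}\Psi(t)=f+\int_{(0,t]}e^{-is\Delta}\Gamma(s)\,\mu({\rm d}s).
\end{equation*}
Define $r\in[1,2)$ by $\frac1r=\frac12+\frac\alpha d$. For $p\in\{p_1,p_2\}$ we have $2\leq(p-1)d/\alpha\leq2^*$, so $m(\Psi)$ is bounded in $L^{d/\alpha}$. Together with \eqref{eq:jump}, this gives $\|\Gamma(s)\|_{W^{1,r}}\lesssim1$.

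For $t'>t+T$, the dispersive estimate from $L^r$ to $L^{r'}$ now yields
\begin{align*}
&\big|\scal{e^{-it'\Delta}\Psi(t')-e^{-i(t+T)\Delta}\Psi(t+T),\,e^{-it\Delta}\Psi(t)-f}_{H^1}\big|\\
&\qquad\lesssim\int_{(t+T,t']}\int_{(0,t]}(s'-s)^{-\alpha}\,\mu({\rm d}s)\,\mu({\rm d}s')\lesssim_{T_*}T^{2-\alpha}.
\end{align*}
(To expand the product, insert a smooth frequency cut-off and remove it afterwards.) Letting $t'\to\infty$, we obtain
\begin{equation*}
\big|\scal{e^{-i(t+T)\Delta}U(t+T),\,e^{-it\Delta}U(t)+f_+-f}_{H^1}\big|\lesssim_{T_*}T^{2-\alpha}.
\end{equation*}
The contribution of $f_+-f$ vanishes as $t\to\infty$, because $e^{-it\Delta}U(t)\wto0$.
\end{proof}

\begin{lem}\label{le:decouple}
Let $u_n$ be solutions of \eqref{eq:nls} that stay in $\bB_K$ on $[0,T]$. Let $r_n$ be bounded in $H^1$ and tend to zero in $L^q$. Then
\begin{equation*}
\scal{u_n(T),e^{iT\Delta}r_n}_{H^1}-\scal{u_n(0),r_n}_{H^1}\to0.
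\end{equation*}
\end{lem}
\begin{proof}
Constants may depend on $T$ here. Let $h_n$ be $r_n$ or one of its first derivatives, and let $z_n(s)=e^{is\Delta}h_n$. By Duhamel's formula, it is enough to show that
\begin{equation}\label{eq:decouple}
\int_0^T\!\!\int m(u_n)\big(|u_n|+|\nabla u_n|\big)|z_n|\to0.
\end{equation}
The functions $u_n$, $\nabla u_n$ and $z_n$ are bounded in $L_t^\infty L_x^2\cap L_t^2L_x^{2^*}$. For every $\eta>0$,
\begin{equation*}
m(u_n)\leq\eta\big(1+|u_n|^{4/(d-2)}\big)+C_\eta b_n,\qquad b_n=\min(|u_n|,1).
\end{equation*}
The first term contributes $O(\eta)$ to \eqref{eq:decouple}, by H\"older's inequality. So it remains to prove that $b_nz_n\to0$ in $L^2_{t,x}$.

Split $\RR^d$ into unit cubes $C$, and split $[0,T]$ into intervals $I$ of length at most $\kappa$, with left endpoints $s_I$. For each $I$, at most $K^2/\kappa$ cubes have $\|u_n(s_I)\|_{H^1(C)}^2>\kappa$. Let $\mathcal L$ be the union of the other cubes. Since $d\geq2^*$, the Sobolev inequality on each cube gives
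\begin{equation*}
\|b_n(s_I)\|_{L^d(\mathcal L)}^d\leq\int_{\mathcal L}|u_n(s_I)|^{2^*}\lesssim\kappa^{2/(d-2)}.
\end{equation*}
By \eqref{eq:holder}, we also have $\|b_n(s)-b_n(s_I)\|_{L^d}^d\lesssim\kappa$ for $s\in I$. Therefore
\begin{equation*}
\|b_nz_n\|_{L^2_{t,x}}\lesssim\big(\kappa^{2/(d-2)}+\kappa\big)^{1/d}\|z_n\|_{L_t^2L_x^{2^*}}+C_\kappa\sup_C\|z_n\|_{L^2([0,T]\times C)}.
\end{equation*}
Local smoothing bounds $e^{is\Delta}h$ in $L_t^2H^{1/2}_{\rm loc}$ by $\|h\|_{L^2}$. By the Aubin--Lions lemma, $h\mapsto e^{is\Delta}h$ is then compact from $L^2$ to $L^2([0,T]\times C)$. Every sequence of translates of $h_n$ tends weakly to zero in $L^2$, so the supremum tends to zero. We let $n\to\infty$ and then $\kappa\to0$.
\end{proof}

We first conclude in the case $\Sigma(t_n)\to0$. For fixed $T\geq1$ and large $n$, there is no kick in $(t_n,t_n+T]$. So \eqref{eq:orthogonal}, Lemma~\ref{le:decouple} and \eqref{eq:finite} give
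\begin{align*}
\|r_n\|_{H^1}^2&=\scal{U(t_n+T),e^{iT\Delta}r_n}_{H^1}+o(1)\\
&=\scal{U(t_n+T),e^{iT\Delta}U(t_n)}_{H^1}-\sum_{j=1}^J\scal{U(t_n+T),e^{iT\Delta}Q_j(\cdot-x_{j,n})}_{H^1}+o(1).
\end{align*}
Choose $\phi_j\in\sS(\RR^d)$ close to $Q_j$ in $H^1$, and apply \eqref{eq:cook} to $(1-\Delta)\phi_j$. With Lemma~\ref{le:double}, we get
\begin{equation*}
\limsup_n\|r_n\|_{H^1}^2\lesssim_{T_*}T^{2-\alpha}+\sum_{j=1}^J\big(\|Q_j-\phi_j\|_{H^1}+C_{\phi_j}T^{1-\alpha}\big).
\end{equation*}
Letting $T\to\infty$ and then $\phi_j\to Q_j$ shows that $r_n\to0$ in $H^1$.

To remove the condition on $\Sigma(t_n)$, we introduce the translation invariant seminorms
\begin{equation*}
[w]_k=\sup\big\{|\scal{w,r}_{H^1}|:\ \|r\|_{H^1}\leq1,\ \|r\|_{L^q}\leq1/k\big\}\leq\|w\|_{H^1}.
\end{equation*}
For fixed $w\in H^1$, approximation by Schwartz functions gives $[w]_k\to0$ as $k\to\infty$. We may assume that Lemma~\ref{le:quiet} holds, with every rational threshold, for the countably many open sets
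\begin{equation*}
B_{k,h,\eps}=\big\{(t,w):[w-e^{it\Delta}h]_k>2\eps\big\},
\end{equation*}
where $k\in\NN$, $\eps>0$ is rational, and $h$ ranges over a countable dense subset of $H^1$.

Suppose that $\|r_n\|_{H^1}>4\eps$ along some sequence in \eqref{eq:finite}, with $\eps$ rational. By \eqref{eq:orthogonal}, for each $k$ we have $[U(t_n)]_k>3\eps$ when $n$ is large. Choose $h$ with $\|h-f_+\|_{H^1}<\eps$. Then $(t_n,\Psi(t_n))\in B_{k,h,\eps}$ for large $n$. Lemma~\ref{le:quiet} provides times $t_k'\geq k$ with
\begin{equation*}
\Sigma(t_k')\leq1/k,\qquad[U(t_k')]_k>\eps.
\end{equation*}
By the case already treated, a subsequence of $U(t_k')$ is a sum of translates of finitely many fixed solitons, up to an error that vanishes in $H^1$. Along it, $[U(t_k')]_k\to0$, which is a contradiction. This proves Theorem~\ref{th:high}.\qed

\begin{thebibliography}{GGM26}

\bibitem[BJM18]{BJM}
\textsc{M.~Borghese}, \textsc{R.~Jenkins}, and \textsc{K.~McLaughlin}.
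Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation.
\emph{Ann. Inst. H. Poincar\'e C} \textbf{35} (2018).

\bibitem[Caz03]{Cazenave}
\textsc{T.~Cazenave}.
\emph{Semilinear Schr\"odinger equations}.
Courant Lecture Notes in Mathematics. American Mathematical Society, 2003.

\bibitem[Cha14]{Chatterjee}
\textsc{S.~Chatterjee}.
Invariant measures and the soliton resolution conjecture.
\emph{Comm. Pure Appl. Math.} \textbf{67} (2014).

\bibitem[CMY21]{CMY}
\textsc{R.~C\^ote}, \textsc{Y.~Martel}, and \textsc{X.~Yuan}.
Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation.
\emph{Arch. Ration. Mech. Anal.} \textbf{239} (2021).

\bibitem[CS88]{CS}
\textsc{P.~Constantin} and \textsc{J.-C.~Saut}.
Local smoothing properties of dispersive equations.
\emph{J. Amer. Math. Soc.} \textbf{1} (1988).

\bibitem[DKM23]{DKM}
\textsc{T.~Duyckaerts}, \textsc{C.~Kenig}, and \textsc{F.~Merle}.
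Soliton resolution for the radial critical wave equation in all odd space dimensions.
\emph{Acta Math.} \textbf{230} (2023).

\bibitem[Fei98]{Feireisl}
\textsc{E.~Feireisl}.
Finite energy travelling waves for nonlinear damped wave equations.
\emph{Quart. Appl. Math.} \textbf{56} (1998).

\bibitem[FX21]{FX}
\textsc{C.~Fan} and \textsc{W.~Xu}.
Decay of the stochastic linear Schr\"odinger equation in $d\geq3$ with small multiplicative noise.
\emph{Stoch. PDE: Anal. Comp.} \textbf{9} (2021).

\bibitem[FXZ21]{FXZ}
\textsc{C.~Fan}, \textsc{W.~Xu}, and \textsc{Z.~Zhao}.
Long time behavior of stochastic NLS with a small multiplicative noise.
arXiv:2111.07212.

\bibitem[G\'er98]{Gerard}
\textsc{P.~G\'erard}.
Description du d\'efaut de compacit\'e de l'injection de Sobolev.
\emph{ESAIM Control Optim. Calc. Var.} \textbf{3} (1998).

\bibitem[GGM26]{GGM}
\textsc{L.~Gassot}, \textsc{P.~G\'erard}, and \textsc{P.~D.~Miller}.
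A proof of the soliton resolution conjecture for the Benjamin--Ono equation.
arXiv:2601.10488.

\bibitem[HJW26]{HJW}
\textsc{A.~Hassell}, \textsc{Q.~Jia}, and \textsc{X.~Wu}.
Scattering in spacetime cones for the nonlinear Schr\"odinger equation.
arXiv:2610.29265.

\bibitem[HK05]{HK}
\textsc{T.~Hmidi} and \textsc{S.~Keraani}.
Blowup theory for the critical nonlinear Schr\"odinger equations revisited.
\emph{Int. Math. Res. Not.} (2005), no.~46.

\bibitem[HO21]{HO}
\textsc{A.~Hannani} and \textsc{S.~Olla}.
A stochastic thermalization of the discrete nonlinear Schr\"odinger equation.
arXiv:2109.01389.

\bibitem[HRZ18]{HRZ}
\textsc{S.~Herr}, \textsc{M.~R\"ockner}, and \textsc{D.~Zhang}.
Scattering for stochastic nonlinear Schr\"odinger equations.
arXiv:1804.10429.

\bibitem[Iub19]{Iubini}
\textsc{S.~Iubini}.
Coupled transport in a linear-stochastic Schr\"odinger equation.
arXiv:1906.00090.

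\bibitem[JL23]{JL}
\textsc{J.~Jendrej} and \textsc{A.~Lawrie}.
Soliton resolution for the energy-critical nonlinear wave equation in the radial case.
\emph{Ann. PDE} \textbf{9} (2023).

\bibitem[Kat87]{Kato}
\textsc{T.~Kato}.
On nonlinear Schr\"odinger equations.
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} \textbf{46} (1987).

\bibitem[KK07]{KK}
\textsc{A.~I.~Komech} and \textsc{A.~A.~Komech}.
Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field.
\emph{Arch. Ration. Mech. Anal.} \textbf{185} (2007).

\bibitem[KT98]{KT}
\textsc{M.~Keel} and \textsc{T.~Tao}.
Endpoint Strichartz estimates.
\emph{Amer. J. Math.} \textbf{120} (1998).

\bibitem[OVY93]{OVY}
\textsc{S.~Olla}, \textsc{S.~R.~S.~Varadhan}, and \textsc{H.-T.~Yau}.
Hydrodynamical limit for a Hamiltonian system with weak noise.
\emph{Comm. Math. Phys.} \textbf{155} (1993).

\bibitem[RSZ21]{RSZ}
\textsc{M.~R\"ockner}, \textsc{Y.~Su}, and \textsc{D.~Zhang}.
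Multi solitary waves to stochastic nonlinear Schr\"odinger equations.
arXiv:2112.07483.

\bibitem[Rue81]{Ruelle}
\textsc{D.~Ruelle}.
Small random perturbations of dynamical systems and the definition of attractors.
\emph{Comm. Math. Phys.} \textbf{82} (1981).

\bibitem[SW22]{SW}
\textsc{A.~Soffer} and \textsc{X.~Wu}.
On the large time asymptotics of Schr\"odinger type equations with general data.
Preprint (2022).

\bibitem[Tao07]{Tao}
\textsc{T.~Tao}.
A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations.
\emph{Dyn. Partial Differ. Equ.} \textbf{4} (2007).

\end{thebibliography}

\end{document}
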